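\documentclass[letterpaper, reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{latexsym,amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf{d}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title{Counting incidences with Lie brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove a Szemer\'edi--Trotter theorem for smooth $d$-parameter families of curves in $d$ dimensions, real or complex. The exponents are read off from the Lie brackets of two vector fields, as in the Tao--Wright theory of averages along curves, and they are sharp for every rational bigraded nilpotent group. The points need not be separated. Applications include tangencies, generalized polygons, and Vinogradov systems over arbitrary finite sets.
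\end{abstract}

\section{Introduction}
Building on \cite{ESZ}, Zahl \cite{Z} bounded the number of order $k$ tangencies among $n$ plane algebraic curves by $O(n^{(k+2)/(k+1)})$. His proof lifts the curves to a space of jets, where tangencies become incidences, and the exponent comes from the dimension of that space. We show that incidence problems of this kind are controlled by a finer invariant: the Lie brackets of the two motions ``slide the point along the curve'' and ``turn the curve about the point.''

Let $\KK$ be $\RR$ or $\CC$. In the complex case, smooth means holomorphic.

\begin{defn}
A \emph{family of curves} consists of a manifold $\Omega$ of dimension $N\geq3$ over $\KK$ and two submersions $\pi_1\colon\Omega\to\Gamma$, $\pi_2\colon\Omega\to\Pi$ whose fibers are one-dimensional and nowhere tangent to each other. We call $\omega\in\Omega$ a \emph{flag}, with \emph{curve} $\pi_1(\omega)$ and \emph{point} $\pi_2(\omega)$.
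\end{defn}

Locally, let $X_i$ be a nonvanishing vector field tangent to the fibers of $\pi_i$. A \emph{bracket} is $X_1$, $X_2$, or an iterated Lie bracket of them. It has \emph{degree} $(a,b)$ if it contains $a$ copies of $X_1$ and $b$ copies of $X_2$. Its \emph{length} is then $a+b$, and its \emph{weight} with respect to $\tau\in(0,\infty)^2$ is $a\tau_1+b\tau_2$.

\begin{defn}\label{regular}
A \emph{frame} on an open set $V$ is a list of brackets $Z_1=X_1$, $Z_2=X_2$, $Z_3=[X_1,X_2]$, $Z_4,\dots,Z_N$ that are linearly independent throughout $V$. Its degree is the sum of their degrees. It is \emph{adapted} to $\tau$ if every bracket is a combination, with smooth coefficients, of frame elements of no greater weight.

A flag is \emph{regular} if it has a neighborhood $V$ for which finitely many rays cut $(0,\infty)^2$ into closed sectors, each with a frame on $V$ adapted to all its points. The degrees of these frames are the \emph{exponents} of the flag.
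\end{defn}

Rescaling $X_1,X_2$ changes a bracket by a unit and by brackets of lower degree, so these notions depend only on the family.

\begin{thm}\label{mainThm}
Let $\Omega_0$ be a compact set of regular flags, let $\mathcal V$ be the finite set of their exponents, and let $\eps>0$. If $E\subset\Omega_0$ is a finite set of flags involving $n$ curves and $m$ points, then
\begin{equation}\label{mainBound}
|E|=O\Big((mn)^\eps\Big(\sum_{(a,b)\in\mathcal V}m^{\frac b{a+b-1}}n^{\frac a{a+b-1}}+m+n\Big)\Big).
\end{equation}
The implicit constant depends only on the family, $\Omega_0$ and $\eps$.
\end{thm}

When $N=3$ the only exponent is $(2,2)$, and we recover the Szemer\'edi--Trotter theorem \cite{ST} up to the factor $(mn)^\eps$.

\begin{rem}
If the brackets span the tangent space everywhere, then the regular flags are dense and open. Indeed, work near a flag where every set of brackets of length at most $N+1$ has constant rank. Start with $X_1,X_2$, and repeatedly add the lightest bracket $[X_i,Z]$, with $Z$ already listed, that is independent of the list. The Leibniz rule shows that the resulting frame is adapted, and the procedure changes only when $\tau$ crosses one of finitely many rays.
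\end{rem}

For the model families no compactness is needed. Let $G$ be a simply connected nilpotent Lie group of dimension at least $3$ whose Lie algebra is generated by $X_1,X_2$. Call $G$ \emph{bigraded} if the sum of the spaces $\mathfrak g_{ij}$ spanned by the brackets of degree $(i,j)$ is direct. Put $(a,b)=\sum(i,j)\dim\mathfrak g_{ij}$.

\begin{cor}\label{groups}
In a bigraded group, $n$ left cosets of $e^{\KK X_1}$ and $m$ left cosets of $e^{\KK X_2}$ form
$$O\big((mn)^\eps(m^{\frac b{a+b-1}}n^{\frac a{a+b-1}}+m+n)\big)$$
intersecting pairs. If the structure constants are rational, this is sharp apart from the factor $(mn)^\eps$.
\end{cor}

The upper bound follows from Theorem \ref{mainThm}, since a basis of brackets is adapted to every $\tau$, and a dilation moves any finite set into a fixed compact set. Sharpness is shown in Section \ref{further}. We now describe some special cases and the earlier work on them.
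\medskip

\noindent{\bf Tangencies}.
Take a $(k+2)$-parameter family of functions $f$ such that $x,f(x),\dots,f^{(k+1)}(x)$ are local coordinates on the space of pairs $(f,x)$. Let the point of $(f,x)$ be the $k$-jet of $f$ at $x$. A bracket containing $X_2$ and $j$ copies of $X_1$ lies in the span of $\operatorname{ad}_{X_1}^iX_2$, $i\le j$. So the only exponent is $(1+\binom{k+2}2,k+2)$. Hence, on a compact set, $n$ of these curves have
$$O\big(n^{1+\frac2{(k+1)(k+2)}+\eps}\big)$$
incidences with jets that are each shared by at least $n^\eps$ of them. The exponent in \cite{Z} is $1+\frac1{k+1}$, although that result also covers jets shared by two curves, and arbitrary curves of bounded degree.
\medskip

\noindent{\bf Generalized polygons and higher dimensions}.
The flag variety of a split simple group of rank two is a family of curves. Any finite set of flags can be moved into the open Bruhat cell, which is a bigraded group with $(a,b)$ equal to the sum of the positive roots. For types $A_2$, $B_2$, $G_2$ this sum is $(2,2)$, $(4,3)$, $(10,6)$. Thus the correct exponents for $m=n$ are
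$$4/3,\qquad 7/6,\qquad 16/15.$$
Type $B_2$ includes tangencies between $m$ directed points and $n$ circles, where our main term is $m^{1/2}n^{2/3}$; Sharir, Solomon and Zlydenko \cite{SSZ} obtained $m^{3/5}n^{3/5}$. For the $G_2$ hexagon, the girth of the incidence graph gives only the exponent $6/5$.

In general the brackets of length at most $j$ span fewer than $2^{j+1}$ dimensions, so $a+b\geq N\log_2N-O(N)$. Every regular family of curves in $d$ dimensions therefore has exponent $1+O(1/(d\log d))$ when $m=n$. Polynomial partitioning gives $1+1/(d+1)$ for curves with two degrees of freedom \cite{SSS}, under non-concentration hypotheses but with no restriction on the number of parameters.
\medskip

\noindent{\bf Translates and Vinogradov systems}.
Let $d\ge2$, and let $\varphi$ be a smooth curve in $\KK^d$, defined near a compact set $T\subset\KK$, with $\varphi',\dots,\varphi^{(d)}$ linearly independent. Its translates form the family $\pi_1(v,t)=v$, $\pi_2(v,t)=v+\varphi(t)$. Here $X_1-X_2$ is $\varphi'\cdot\nabla_v$, and the nonzero brackets of length $j\ge2$ are $\pm\varphi^{(j)}\cdot\nabla_v$. So the exponents are $(1+\binom d2,d)$ and $(d,1+\binom d2)$. Cutting $\KK^d$ into unit cubes removes the need to bound $v$. Thus $n$ points and $n$ translates of $\varphi(T)$ have $O(n^{1+1/D+\eps})$ incidences, where $D=\binom{d+1}2$.

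\begin{cor}\label{vinogradov}
For each $\eps>0$ there is an $h$ such that for every finite $A\subset T$, the equation
$$\varphi(t_1)+\dots+\varphi(t_h)=\varphi(t_{h+1})+\dots+\varphi(t_{2h})$$
has $O(|A|^{2h-D+\eps})$ solutions in $A$. For $\varphi(t)=(t,\dots,t^d)$ this holds for every finite $A\subset\CC$.
\end{cor}

The number $D$ is optimal, as $A=\{1,\dots,n\}$ shows. For that set, Bourgain, Demeter and Guth \cite{BDG} proved the bound for all $h\ge D$. The losses in their method depend on the spacing of $A$; see \cite{BD,M} for the problem of removing this dependence when $d=2$.
\medskip

\noindent{\bf Averages along curves}.
Theorem \ref{mainThm} is a discrete counterpart of the $L^p$-improving theorem of Tao and Wright \cite{TW}. Our exponents are the vertices of their Newton polygon. We borrow their two-parameter Carnot--Carath\'eodory balls (see also \cite{NSW,St}) and Christ's method of iterated flows \cite{C}.

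Applied once, that method is far from giving \eqref{mainBound}. We apply it at every scale and add up the gains, in the spirit of local entropy averages \cite{HS}. The main step is Lemma \ref{oneStep}, in which the spacing of the points along a curve is used once for each bracket direction. A second difficulty is that an arbitrary finite set has no preferred scales. Lemmas \ref{lacunary} and \ref{lengths} show that a set with many incidences does. The bookkeeping uses Hrushovski's coarse dimension \cite{H}, as in Bays and Breuillard \cite{BB}.

\section{Preliminaries}
We write $A\lesssim B$ for $A=O(B)$, and $A\approx B$ if $A\lesssim B\lesssim A$. The problem is symmetric in the indices $1$ and $2$, and we use the mirror image of each statement freely.
\medskip

\noindent{\bf Local geometry}.
Fix a regular flag, a neighborhood $V$ as in Definition \ref{regular}, and a much smaller neighborhood $V'$. In particular, flags in $V'$ with the same image under $\pi_i$ are joined by a short integral curve of $X_i$. Choose a function $x$ of the point and a function $y$ of the curve, and rescale the vector fields, so that
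$$X_1x=X_2y=1,\qquad X_1y=X_2x=0.$$
All other brackets annihilate $x$ and $y$. If $\omega\in V'$ has curve $u$ and $z\in x(V')$, let $u(z)=\pi_2(e^{(z-x(\omega))X_1}\omega)$ be the point of $u$ with $x$-coordinate $z$. Distances between points are measured in fixed coordinates.

\begin{lem}\label{diverge}
If $\omega,\omega'\in V'$ have the same point and have curves $u,u'$, then
$$|u(z)-u'(z)|\approx|z-x(\omega)|\,|y(\omega)-y(\omega')|.$$
\end{lem}
\begin{proof}
The function $\pi_2(e^{sX_1}e^{tX_2}\omega)-\pi_2(e^{sX_1}\omega)$ vanishes when $st=0$. Its mixed derivative at the origin is $\pm d\pi_2[X_1,X_2]\neq0$.
\end{proof}

Let $\mathcal Z$ be the finite set of brackets occurring in the frames, and let $R$ be their greatest length. For a bracket $Z$ of degree $(a,b)$ put $Z^\tau=e^{-a\tau_1-b\tau_2}Z$. Let $d_\tau(\omega,\omega')$ be the infimum of the times needed to travel from $\omega$ to $\omega'$ in $V$ with velocity $\sum_{Z\in\mathcal Z}c_Z(t)Z^\tau$, where $|c_Z|\le1$. This metric increases with $\tau$. Both coordinates of $\tau$ will always be large.

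Given $\tau$, take the frame $Z_1,\dots,Z_N$ of a sector containing $\tau$, and write $(a_l,b_l)$ for the degree of $Z_l$. Note that $a_l\ge1$ for $l\ne2$, and $b_l\geq1$ for $l\neq1$. The \emph{$\tau$-chart} at $\omega$ is
$$\Theta(t)=\exp\Big(\sum_l t_lZ_l^\tau\Big)\omega.$$
In this chart $x=x(\omega)+e^{-\tau_1}t_1$ and $y=y(\omega)+e^{-\tau_2}t_2$.

\begin{lem}\label{chart}
There is a $c>0$, independent of $\omega$ and $\tau$, such that $\Theta$ is a diffeomorphism on $\{|t|<c\}$. In this chart the fields $Z_l^\tau$ have uniformly bounded derivatives of every order, their determinant is $\approx1$, and $d_\tau$ is comparable to the Euclidean metric on $\{|t|<c/2\}$.
\end{lem}
\begin{proof}
The map $\Theta$ is a diagonal contraction followed by $t\mapsto\exp(\sum t_lZ_l)\omega$, and the latter is a diffeomorphism on a ball of fixed radius. By adaptedness, $[Z_i^\tau,Z_j^\tau]=\sum_lc_{ij}^lZ_l^\tau$, where each $c_{ij}^l$ is a fixed smooth function times a constant in $[0,1]$. So $c_{ij}^l\circ\Theta$ has uniformly bounded derivatives.

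Write $\partial_i\Theta=\sum_lA_{li}Z_l^\tau$. The variational equation of the flow says that $W(s)=sA(st)$ satisfies
$$W'=\mathrm{Id}-\Big(\sum_it_ic_{ij}^l(\Theta(st))\Big)_{l,j}W,\qquad W(0)=0.$$
Hence $A$ has uniformly bounded derivatives and $A(0)=\mathrm{Id}$. This proves the claims about $Z_l^\tau$. The claim about $d_\tau$ follows, because each $Z^\tau$ with $Z\in\mathcal Z$ is a bounded combination of the $Z_l^\tau$.
\end{proof}

Fix a small constant $c_0\in(0,1)$. Chaining the charts shows that a $d_\tau$-ball of bounded radius contains boundedly many points of any $c_0$-separated set. We also have the following, where $u$ is the curve of $\omega$, $x'=x(\omega')$ and $\lambda\ge0$:
\begin{align}
d_\tau(\omega,\omega')\le2c_0&\ \Longrightarrow\ |\pi_2(\omega')-u(x')|\lesssim e^{-\tau_1-\tau_2},\label{nearCurve}\\
d_{\tau+(0,\lambda)}(\omega,\omega')\le2c_0&\ \Longrightarrow\ d_\tau(\omega',e^{(x'-x(\omega))X_1}\omega)\lesssim e^{-\lambda}.\label{nearFlow}
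\end{align}
For \eqref{nearFlow}, join the two flags on the right by a segment in the $(\tau+(0,\lambda))$-chart. Since $t_1$ is constant on it, its velocity involves only the $Z_l$ with $l\ne1$. For \eqref{nearCurve}, also move $\omega'$ along $X_2$ to match the $y$-coordinates. The velocity then involves only the $Z_l$ with $l\geq3$.

For even $M$ and small $\xi\in\KK^M$, put $s_i=\xi_i-\xi_{i-2}$, with $\xi_{-1}=\xi_0=0$. In the $\tau$-chart at $\omega$, define
$$\Phi(\xi)=e^{s_MX_2^\tau}e^{s_{M-1}X_1^\tau}\cdots e^{s_2X_2^\tau}e^{s_1X_1^\tau}\omega.$$

\begin{lem}\label{flows}
There are $M$ and $m_0\ge1$ with the following property. For all $\omega,\tau$ there is a set of $N-1$ odd indices $i$ such that the minor $\mathcal J=\det(\partial\Phi_l/\partial\xi_i)_{l\ne2}$ has a Taylor coefficient at $0$ of order at most $m_0$ and modulus $\gtrsim1$.
\end{lem}
\begin{proof}
By Lemma \ref{chart}, the pairs $(X_1^\tau,X_2^\tau)$ form a precompact family in $C^\infty$. So it suffices to show that for each pair $(Y_1,Y_2)$ in its closure, some such minor has a nonzero Taylor series. We work over the fraction field of the formal power series, and we may use the variables $s_i$ in place of $\xi_i$.

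Let $\phi_i$ be the composition of the first $i$ flows. For odd $i$, pulling $\partial\Phi/\partial s_i$ back by $\phi_M$ gives $v_i=(\phi_{i-1}^*Y_1)(0)$. These vectors lie in $\ker dt_2$, and we must show that they span it.

Suppose $i$ is even and $v_1,v_3,\dots,v_{i-1}$ do not span. Then some covector $\zeta$, depending only on $s_1,\dots,s_i$, annihilates them but not $\ker dt_2$. Expand $v_{i+2R+1}$ in the variables $s_{i+1},\dots,s_{i+2R}$. The coefficients include $(\phi_i^*Z)(0)$ for every $Z=[Y_{j_1},[\dots,[Y_{j_r},Y_1]]]$ with $0\le r\le R$. These vectors span $\ker dt_2$, since they do so at $s=0$. Hence $\zeta(v_{i+2R+1})\ne0$, and the span has grown. So $M=2N(R+1)$ suffices.
\end{proof}

\noindent{\bf Distances in a finite set}.
The next lemma is a variant of the heavy path decomposition \cite{SlT}. It says that a point nearly determines the scale of its distance to any other point, with few exceptions.

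\begin{lem}\label{lists}
Let $\mathcal Y$ be a metric space with at most $H$ elements, and suppose $H^\eps\ge2$. Each $v\in\mathcal Y$ has a \emph{long list} $\mathcal L(v)\subset\mathbb Z$ of size $O(H^\eps\log H)$, and a \emph{short list} $\mathcal S(v)\subset\mathcal L(v)$ of size at most $4/\eps$, such that
$$\lfloor\log_2\operatorname{dist}(v,v')\rfloor\in\mathcal L(v)\cup\mathcal S(v')\qquad\text{whenever }v\ne v'.$$
\end{lem}
\begin{proof}
Let $n_j(v)$ count the elements within distance $2^j$ of $v$. Put $j$ in $\mathcal S(v)$ if $n_{j+2}(v)>H^\eps n_{j-2}(v)$, and in $\mathcal L(v)$ if $n_{j+2}(v)\ge(1+H^{-\eps})n_{j-2}(v)$. The size bounds follow by multiplying these ratios in each residue class modulo $4$. If $j=\lfloor\log_2\operatorname{dist}(v,v')\rfloor\notin\mathcal S(v')$, then $n_{j-2}(v')\ge H^{-\eps}n_{j+2}(v')\ge H^{-\eps}n_{j-2}(v)$. Since $n_{j+2}(v)\geq n_{j-2}(v)+n_{j-2}(v')$, we get $j\in\mathcal L(v)$.
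\end{proof}

\noindent{\bf Coarse dimension}.
Let $E_\nu\subset V'$ be finite sets with $|E_\nu|\to\infty$. Enrich the real field with the finite subsets of each $\RR^j$ and their cardinalities, a symbol for $E_\nu$, symbols for the countably many fixed functions used in this paper, and Skolem functions. Take a nonprincipal ultraproduct, and let $E$ be the resulting pseudofinite set. In the ultraproduct, $A\lesssim B$ means that $A/B$ is bounded by a standard constant.

For a tuple $v$ and a finite set of parameters $C$, define
$$\dd(v/C)=\inf\Big\{\operatorname{st}\frac{\log|X|}{\log|E|}:\ X\text{ is $C$-definable and pseudofinite, and }v\in X\Big\}.$$
We apply this only to definable functions of finitely many flags of $E$, so it is always finite. It depends only on the type of $(v,C)$, and it decreases as $C$ grows. We use three standard facts (\cite[\S2]{H}, \cite[\S2]{BB}).
\begin{itemize}
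\item $\dd(vw/C)=\dd(v/wC)+\dd(w/C)$.
\item If $C\subset C'$, there is a $v'$ with the same type as $v$ over $C$ and with $\dd(v'/C')=\dd(v/C)$. We call it a copy of $v$ over $C$, \emph{independent} of $C'$.
\item There is an $\omega\in E$ with $\dd(\omega)=1$.
\end{itemize}
Thus $\dd$ obeys the same rules as conditional entropy. In particular, independence is symmetric and passes to definable functions. We say that $C$ \emph{determines} $v$ if $\dd(v/C)=0$. This holds, for example, if $v$ lies in a finite $C$-definable set.

\begin{lem}\label{poly}
Let $Q$ be a polynomial of degree at most $m_0$ in $M$ variables, with $C$-definable coefficients of maximum modulus $\|Q\|$. Let $0<\varsigma<1$. Suppose that $\xi_1,\dots,\xi_M$ are bounded, and that no $\xi_i$ lies within $\varsigma$ of a complex number definable from $C,\xi_1,\dots,\xi_{i-1}$. Then $|Q(\xi)|\gtrsim\varsigma^{Mm_0}\|Q\|$.
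\end{lem}
\begin{proof}
In one variable, factor $Q$ and note that $|\xi_1-z|\gtrsim\varsigma(1+|z|)$ for each root $z$. In general, apply this to the largest coefficient of $Q$ as a polynomial in the other variables. Then substitute $\xi_1$ and use induction.
\end{proof}

\section{Proof of Theorem \ref{mainThm}}
Suppose the theorem fails for some $\eps$. Cover $\Omega_0$ by finitely many neighborhoods $V'$ as above. One of them contains a sequence of counterexamples, and we pass to the ultraproduct. Fix $\omega\in E$ with $\dd(\omega)=1$. Let $u$ be its curve, $p$ its point, and $x,y$ its coordinates. Put
$$\alpha_0=\dd(\omega/u),\qquad\beta_0=\dd(\omega/p).$$

Let $\bar m,\bar n$ be the standard parts of $\log m/\log|E|$ and $\log n/\log|E|$. Then $\alpha_0\ge1-\bar n$ and $\beta_0\geq1-\bar m$. Also $\bar m+\bar n\ge1$, since $|E|\le mn$. The failure of \eqref{mainBound} therefore gives $\alpha_0,\beta_0>0$, and $a\alpha_0+b\beta_0>1$ for every $(a,b)\in\mathcal V$. We will obtain a contradiction by proving
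\begin{equation}\label{goal}
\min_{(a,b)\in\mathcal V}(a\alpha_0+b\beta_0)\le1.
\end{equation}

For each $\tau$, choose definably a maximal $c_0$-separated subset of $E$ in the metric $d_\tau$. The \emph{cell} $B_\tau$ of $\omega$ is the pair consisting of $\tau$ and a nearest point of this subset, called its \emph{center}. The cell locates $x$ to within $e^{-\tau_1}$ and $y$ to within $e^{-\tau_2}$. It is determined by $\tau$ together with any flag at bounded $d_\tau$-distance from $\omega$. In particular, given $\tau$, it is determined by any cell $B_{\tau'}$ with $\tau'\ge\tau$ coordinatewise. Given $\tau$, it is also determined by $u$ and an approximation to $x$ with error $O(e^{-\tau_1})$.
\medskip

\noindent{\bf Choosing the scales}.
We first show that the points on a curve cannot be lacunary.

\begin{lem}\label{lacunary}
Let $z\in x(E)$ be definable from $p$, with $z\ne x$. Then $u$ and $z$ determine $\lambda=\lfloor\log_2|x-z|\rfloor$.
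\end{lem}
\begin{proof}
Fix a rational $\eps'>0$. Apply Lemma \ref{lists}, with $H=|E|$ and $\eps'$, to the images of $\pi_1(E)$ under the maps $v\mapsto y(v)$ and $v\mapsto v(z)$. This gives lists $\mathcal L_i(u)\supset\mathcal S_i(u)$ for $i=1,2$, definable from $u$ and $z$. The short lists are finite. Let $C$ consist of those entries of $\mathcal S_1(u)$ and $\mathcal S_2(u)$ that are determined by $p$.

Let $\omega'$ be a copy of $\omega$ over $pC$, independent of $\omega$, and let $u'$ be its curve. Then $\dd(\omega'/\omega)=\dd(\omega'/p)=\beta_0>0$, so $u'\ne u$. Put
$$j_1=\lfloor\log_2|y(u)-y(u')|\rfloor,\qquad j_2=\lfloor\log_2|u(z)-u'(z)|\rfloor.$$
By Lemma \ref{diverge}, $\lambda=j_2-j_1+O(1)$. If $j_i\in\mathcal L_i(u)$ for both $i$, then $\dd(\lambda/uz)\le2\eps'$. The same holds if $j_i\in\mathcal L_i(u')$ for both $i$, because $\omega$ and $\omega'$ have the same type over $p$.

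Suppose neither case occurs. Then $j_i\notin\mathcal L_i(u)$ for some $i$, so $j_i\in\mathcal S_i(u')$. The other index $i'$ must have $j_{i'}\notin\mathcal L_{i'}(u')$, so $j_{i'}\in\mathcal S_{i'}(u)$. Now $j_i=j_{i'}\pm\lambda+O(1)$ is determined by $\omega$, and it is definable from $\omega'$. By independence it is determined by $p$. The entry in the same position of $\mathcal S_i(u)$ is then also determined by $p$, so it belongs to $C$. Since $\omega$ and $\omega'$ have the same type over $C$, that entry equals $j_i$. This contradicts $j_i\notin\mathcal L_i(u)$. Finally, let $\eps'\to0$.
\end{proof}

For rational $\gamma\in[0,1]$ and $z\in\KK$, let $r_\gamma(z)$ be the least radius of a closed ball about $z$ containing more than $|E|^{1-\gamma}$ elements of $x(E)$. Replace it by $1$ if it is larger or does not exist. This function is $1$-Lipschitz. Let $I_\gamma$ be the dyadic interval (or square) containing $x$ whose side lies in $(r_\gamma(x)/20,r_\gamma(x)/10]$. The Lipschitz property gives
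\begin{equation}\label{locate}
\text{any number within $r_\gamma(x)/2$ of $x$ determines $I_\gamma$.}
\end{equation}
In particular $I_{\gamma'}$ determines $I_\gamma$ when $\gamma\le\gamma'$. We have $\dd(I_0/u)=0$. Also $\dd(I_1/u)=\alpha_0$, since $I_1$ contains only one element of $x(E)$.

\begin{lem}\label{continuous}
If $\gamma<\gamma'$, then $\dd(I_{\gamma'}/uI_\gamma)\le\gamma'-\gamma$.
\end{lem}
\begin{proof}
Write $r=r_{\gamma'}$. If $r(x)\ge r_\gamma(x)/10$, then $I_\gamma$ determines $I_{\gamma'}$. Otherwise consider all $z\in x(E)\cap I_\gamma$ that have the same $I_\gamma$ as $x$ and satisfy $r(z)<r_\gamma(z)/10$. The closed balls of radius $r(z)$ about these numbers each contain more than $|E|^{1-\gamma'}$ elements of $x(E)$. They all lie within $r_\gamma(x)/2$ of $x$, so their union contains at most $|E|^{1-\gamma}$ elements.

Select disjoint balls greedily, in order of increasing radius. At most $|E|^{\gamma'-\gamma}$ are selected. The ball about $x$ meets a selected ball, with center $z$ and radius $r(z)\le r(x)$. We choose $z$ definably from $x$. Then $\dd(z/I_\gamma)\le\gamma'-\gamma$ and $r(x)\approx\max(r(z),|x-z|)$. So either $x=z$, or $I_{\gamma'}$ is determined by $z$ and $\lfloor\log_2|x-z|\rfloor$. Now apply Lemma \ref{lacunary}.
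\end{proof}

The values $\dd(I_\gamma/u)$ in $(0,\alpha_0)$ therefore form a dense subset $\mathcal A$. For each $\alpha\in\mathcal A$ fix one $\gamma$ that attains it. Write $I[\alpha]=I_\gamma$, and let $e^{-\lambda_1(\alpha)}$ be its side. Define $\mathcal B\subset(0,\beta_0)$, $J[\beta]$ and $\lambda_2(\beta)$ in the same way from $y$ and $p$. Thus
$$\dd(I[\alpha]/u)=\alpha,\qquad\dd(J[\beta]/p)=\beta.$$
A dyadic cube has only finitely many subcubes of comparable size. Hence $\lambda_1(\alpha)$ is infinite, and so is $\lambda_1(\alpha')-\lambda_1(\alpha)$ when $\alpha<\alpha'$.

Let $B[\alpha,\beta]$ be the cell at $\tau=(\lambda_1(\alpha),\lambda_2(\beta))$. By \eqref{locate}, it is determined by any cell with larger $\tau$. So
$$F(\alpha,\beta)=\dd(B[\alpha,\beta])\in[0,1]$$
is nondecreasing in each variable. Extend $F$ to a function on $(0,\alpha_0)\times(0,\beta_0)$ with the same property.

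The next lemma compares the scales along curves with the scales along pencils.

\begin{lem}\label{lengths}
Let $\alpha<\alpha'$ be in $\mathcal A$, and let $\beta<\beta'<\beta''$ be in $\mathcal B$. If
$$\lambda_2(\beta'')-\lambda_2(\beta')\ge2\big(\lambda_1(\alpha')-\lambda_1(\alpha)\big),$$
then $F(\alpha,\beta'')-F(\alpha,\beta)\ge\alpha'-\alpha$.
\end{lem}
\begin{proof}
Let $\tilde\omega$ be a copy of $\omega$ over $pJ[\beta]$, independent of $\omega$. Let $\tilde u$ be its curve and $\tilde y$ its $y$-coordinate. Since $\dd(J[\beta']/\tilde\omega)=\beta'-\beta>0$, the mirror image of \eqref{locate} gives $|y-\tilde y|\gtrsim e^{-\lambda_2(\beta')}$.

Consider any flag of $E$ that has the same cell as $\omega$ at the scale of $B[\alpha,\beta'']$, and whose point lies on $\tilde u$. Let $z$ be its $x$-coordinate. By \eqref{nearCurve} and Lemma \ref{diverge},
$$|z-x|\,|y-\tilde y|\approx|\tilde u(z)-u(z)|\lesssim e^{-\lambda_1(\alpha)-\lambda_2(\beta'')}.$$
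So $|z-x|$ is an infinitesimal multiple of $e^{-\lambda_1(\alpha')}$. Such flags exist, since $\omega$ is one, and we can choose one definably from $\tilde u$ and $B[\alpha,\beta'']$. By \eqref{locate}, these two objects determine $I[\alpha']$.

On the other hand, $\tilde u$ and $I[\alpha]$ determine $B[\alpha,\beta]$, because $y,\tilde y\in J[\beta]$. Therefore
$$F(\alpha,\beta'')-F(\alpha,\beta)\ge\dd(B[\alpha,\beta'']/\tilde uI[\alpha])\geq\dd(I[\alpha']/\tilde uI[\alpha])=\alpha'-\alpha.\qedhere$$
\end{proof}

\noindent{\bf The gain at one scale}.
Suppose that $\tau_1,\tau_2,\eta$ are definable from $C$, and that $\eta$, $\tau_1-\eta$ and $\tau_2-\eta$ are positive and infinite. For rational $s,t$, let $x_s$ and $y_t$ be the dyadic cubes containing $x$ and $y$ with sides $\approx e^{-\tau_1-s\eta}$ and $\approx e^{-\tau_2-t\eta}$. Let $B(s,t)$ be the cell at $(\tau_1+s\eta,\tau_2+t\eta)$.

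\begin{lem}\label{oneStep}
For each rational $\delta\in(0,1/2)$ there is a rational $\kappa\in(0,\delta)$, depending only on $\delta$ and the family, such that the following holds. Suppose that $B(0,0)\in C$, and that the scales $(\tau_1+s\eta,\tau_2+t\eta)$ with $-1\le s,t\le R$ lie in one sector. Put $g(s)=\dd(x_s/uC)$, $h(t)=\dd(y_t/pC)$, and
$$\Delta=\big[\dd(x_R/C)-\dd(x_R/B(0,R)C)\big]+\big[\dd(y_R/C)-\dd(y_R/B(R,0)C)\big].$$
If $g(\kappa)>0$ and $h(\kappa)>0$, then
$$\dd(B(1,0)/C)\ge\sum_{l\ne2}\big(g(a_l-\delta)-g(\delta)\big)-NM\Delta.$$
\end{lem}
\begin{proof}
Put $\theta=\delta/(m_0+2)$, $\kappa=\theta/(2Mm_0)$, $\sigma=e^{-\eta}$ and $\tau^+=\tau-(\theta\eta,\theta\eta)$.

\emph{A random walk.} Let $\omega_0=\omega$. For odd $i\le M$, let $\omega_i$ be a copy of $\omega_{i-1}$ over $C$ and the cell $B(0,R)$ of $\omega_{i-1}$, independent of $\omega_0,\dots,\omega_{i-1}$. For even $i$, use $B(R,0)$ instead. All the $\omega_i$ have the same type over $C$, so they share the cell $B(0,0)$. Define
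$$\xi_i=\begin{cases}e^{\tau_1^+}(x(\omega_i)-x(\omega_0)),&i\text{ odd},\\ e^{\tau_2^+}(y(\omega_i)-y(\omega_0)),&i\text{ even}.\end{cases}$$
Then $|\xi_i|\lesssim\sigma^\theta$. By \eqref{nearFlow} and its mirror image, in the $\tau^+$-chart at $\omega_0$ we have
\begin{equation}\label{walk}
\omega_M=\Phi(\xi)+O(\sigma^R).
\end{equation}

Let $\zeta_i$ be $x_R(\omega_i)$ for odd $i$ and $y_R(\omega_i)$ for even $i$. By construction, $\dd(\zeta_i/\omega_0\cdots\omega_{i-1}C)\ge\dd(\zeta_i/C)-\Delta$. Summing over $i$ gives $\dd(\zeta_1\cdots\zeta_M/\omega_0C)\geq\sum_i\dd(\zeta_i/C)-M\Delta$. Hence, if $W_i$ consists of $\omega_0$ and all $\zeta_j$ with $j\ne i$, then
\begin{equation}\label{indep}
\dd(\zeta_i/W_iC)\ge\dd(\zeta_i/C)-M\Delta.
\end{equation}

\emph{The Jacobian.} Since $u$ and $C$ determine $B(0,R)$, for odd $i$ we have
$$\dd(x_\kappa(\omega_i)/\omega_0\cdots\omega_{i-1}C)=\dd(x_\kappa/B(0,R)C)\geq g(\kappa)>0.$$
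The same holds for even $i$ with $y$ and $h$. So the numbers $\sigma^{-\theta}\xi_i$ satisfy the hypothesis of Lemma \ref{poly} over $C\omega_0$, with $\varsigma=\sigma^\kappa$.

Let $\mathcal J$ be the minor from Lemma \ref{flows}, and let $Q$ be its Taylor polynomial of degree $m_0$. The polynomial $Q(\sigma^\theta\,\cdot)$ has a coefficient of modulus $\gtrsim\sigma^{m_0\theta}$. Thus $|Q(\xi)|\gtrsim\sigma^{(m_0+1/2)\theta}$. The Taylor remainder is $O(\sigma^{(m_0+1)\theta})$, so
\begin{equation}\label{jac}
|\mathcal J(\xi)|\gtrsim\sigma^{(m_0+1/2)\theta}\geq\sigma^{\delta-\theta}.
\end{equation}

\emph{Recovering the steps from the endpoint.} Let $B'$ be the cell $B(1,0)$ of $\omega_M$. Let $\Psi$ be the map $\Phi$ written in the $\tau^+$-chart at the center of $B'$. The flag $\omega_M$ has bounded coordinates in the $(\tau+(\eta,0))$-chart at that center, and the two charts differ by a diagonal scaling. So \eqref{walk} gives
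\begin{equation}\label{box}
|\Psi_l(\xi)|\lesssim\sigma^{a_l}\qquad(l\ne2).
\end{equation}
The passage from $\Phi$ to $\Psi$ changes $t_2$ by a constant, and its differential is bounded with bounded inverse. Hence \eqref{jac} also holds for the corresponding minor of $\Psi$.

Order the rows of this minor as $l_1,\dots,l_{N-1}$, so that $a_{l_1}\ge\dots\ge a_{l_{N-1}}$. By repeatedly expanding along the last row, we can order its columns as $i_1,\dots,i_{N-1}$ so that every leading principal minor is $\gtrsim\sigma^{\delta-\theta}$ in modulus.

For $1\le j\le N-1$, let $D_j$ consist of $C$, $\omega_0$, the coarse cubes $x_\delta(\omega_{i_1}),\dots,x_\delta(\omega_{i_j})$, and all $\zeta_i$ with $i\notin\{i_1,\dots,i_j\}$. We claim that
\begin{equation}\label{decode}
B'\text{ and }D_j\text{ determine }x_{a_{l_j}-\delta}(\omega_{i_j}).
\end{equation}
Indeed, the map $\Psi$ is definable from $B'$ and $D_j$. Let $\tilde\xi$ be any vector that is consistent with $D_j$ and satisfies \eqref{box} with the same constants. Then $\tilde\xi_i-\xi_i$ is $O(\sigma^\delta)$ for $i\in\{i_1,\dots,i_j\}$, and $O(\sigma^R)$ for the other $i$. So for $l\in\{l_1,\dots,l_j\}$,
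$$\sum_{r\le j}\Big(\frac{\partial\Psi_l}{\partial\xi_{i_r}}(\xi)+O(\sigma^\delta)\Big)(\tilde\xi_{i_r}-\xi_{i_r})=O(\sigma^{a_{l_j}}).$$
The determinant of this system is $\gtrsim\sigma^{\delta-\theta}$ in modulus. Hence $|\tilde\xi_{i_j}-\xi_{i_j}|\lesssim\sigma^{a_{l_j}-\delta+\theta}$, which proves \eqref{decode}.

\emph{Counting.} Let $D_0$ consist of $C$, $\omega_0$ and all the $\zeta_i$. Then $D_{j-1}$ and $D_j\zeta_{i_j}$ determine each other. By additivity and \eqref{decode},
\begin{align*}
\dd(B'/D_j)-\dd(B'/D_{j-1})&=\dd(\zeta_{i_j}/D_j)-\dd(\zeta_{i_j}/B'D_j)\\
&\ge\dd(x_{a_{l_j}-\delta}(\omega_{i_j})/D_j).
\end{align*}
The set $D_j$ is determined by $C$, $W_{i_j}$ and $x_\delta(\omega_{i_j})$. So by \eqref{indep}, the last quantity is at least
$$\dd(x_{a_{l_j}-\delta}/x_\delta C)-M\Delta\ \ge\ g(a_{l_j}-\delta)-g(\delta)-M\Delta.$$
Sum over $j$, and use $\dd(B(1,0)/C)=\dd(B'/C)\ge\dd(B'/D_{N-1})$.
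\end{proof}

\noindent{\bf Adding up the gains}.

\begin{lem}\label{gradient}
If $F$ is differentiable at $(\alpha^*,\beta^*)$ with gradient $(A_1,A_2)$, then $A_1\ge a$ and $A_2\ge b$ for some $(a,b)\in\mathcal V$.
\end{lem}
\begin{proof}
Choose in turn a small rational $\delta$, a large integer $q$, a much smaller $\delta_0$, and then $\ell>0$. We take $\ell$ so small that on the square
$$\Sigma=(\alpha^*,\alpha^*+\ell)\times(\beta^*,\beta^*+\ell),$$
the function $F$ is within $\delta_0\ell$ of an affine function with gradient $(A_1,A_2)$. In this proof, implicit constants depend only on $A_1,A_2$ and the family.

\emph{A common scale.} An $x$-\emph{segment} is an interval $[\alpha,\alpha']$ with endpoints in $\mathcal A\cap(\alpha^*,\alpha^*+\ell)$. Its \emph{mass} is $\alpha'-\alpha$, and its \emph{extent} is $\lambda_1(\alpha')-\lambda_1(\alpha)$. Define $y$-segments likewise.

Suppose a $y$-segment of mass $\mu'$ has at least twice the extent of an $x$-segment of mass $\mu$. Letting $\beta\uparrow\beta'$ in Lemma \ref{lengths} gives $\mu\le A_2\mu'+2\delta_0\ell$. The mirror statement also holds. Put $L=A_1+A_2+3$. Applying these facts twice, we see that a segment of mass $\mu'\ge\delta_0\ell$ has at most four times the extent of any segment, of either kind, of mass at least $2L^2\mu'$.

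Now subdivide segments into pieces of mass $\approx\delta_0\ell$. It follows that there are an infinite $\Lambda$ and a constant $L'\approx1$ such that
\begin{equation}\label{biLip}
\text{every segment of mass $\mu\ge L'\delta_0\ell$ has extent $\approx(\mu/\ell)\Lambda$.}
\end{equation}
Take $\Lambda$ to be the extent of a fixed $x$-segment of mass at least $\ell/2$, rounded to a power of $2$. Then $\Lambda$ is definable from $p$. It is comparable to the extent of a fixed $y$-segment, so it is also determined by $u$.

Fix $(\alpha_1,\beta_1)\in\Sigma\cap(\mathcal A\times\mathcal B)$ near the lower left corner of $\Sigma$, and let $C=\{\Lambda,B[\alpha_1,\beta_1]\}$. Over $u$, the set $C$ and the cube $I[\alpha_1]$ determine each other. Over $p$, the same holds for $C$ and $J[\beta_1]$.

By \eqref{biLip}, the scales $(\lambda_1(\alpha),\lambda_2(\beta))$, for $(\alpha,\beta)\in\Sigma$ above $(\alpha_1,\beta_1)$, span a rectangle with both sides $\approx\Lambda$. The sector boundaries are finitely many lines, so they miss some subsquare of side $\approx\Lambda$. We can therefore find $C$-definable $\tau_1,\tau_2$ and $\eta\approx\Lambda/q$ such that the scales $(\tau_1+s\eta,\tau_2+t\eta)$, $-1\le s,t\le q$, lie in this rectangle and in a single sector. Let $(a,b)$ be the degree of its frame, so that $a=\sum_{l\ne2}a_l$. Define $x_s$, $y_t$, $B(s,t)$ as before, and put
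$$g(s)=\alpha_1+\dd(x_s/uC),\qquad h(t)=\beta_1+\dd(y_t/pC).$$

If $\lambda_1(\alpha)\ge\tau_1+s\eta$, then $I[\alpha]$ determines $x_s$ over $C$, so $g(s)\le\alpha$. If $\lambda_1(\alpha)\le\tau_1+s\eta$, then $x_s$ determines $I[\alpha]$, so $g(s)\ge\alpha$. Thus $\alpha<g(s)<\alpha'$ implies $\lambda_1(\alpha)<\tau_1+s\eta<\lambda_1(\alpha')$, and similarly for $h$. This has two consequences. First, let $\kappa$ be as in Lemma \ref{oneStep}. Since $\delta_0$ is small compared with $\kappa/q$, \eqref{biLip} gives
\begin{equation}\label{gLip}
g(s')-g(s)\approx h(s')-h(s)\approx(s'-s)\ell/q\qquad\text{whenever }s'-s\ge\kappa.
\end{equation}
Second, we can sandwich the cells $B(s,t)$ between cells $B[\alpha,\beta]$. For $s\le s'$ and $t\le t'$ this gives
\begin{equation}\label{upper}
\dd(B(s',t')/B(s,t)C)\le A_1(g(s')-g(s))+A_2(h(t')-h(t))+2\delta_0\ell.
\end{equation}

\emph{A good row.} For integers $0\le i,j\le q-R$, apply Lemma \ref{oneStep} at the scale of $B(i,j)$, with parameter set $CB(i,j)$. The functions in that lemma become $g(i+s)-g(i)$ and $h(j+t)-h(j)$. Its positivity hypotheses hold by \eqref{gLip}. Write $\Delta_{ij}$ for the error term.

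The first part of $\Delta_{ij}$ is $\dd(x_{i+R}/B(i,j)C)-\dd(x_{i+R}/B(i,j+R)C)$. Its sum over $j$ telescopes, and is at most
$$R\,\dd(x_{i+R}/B(i,0)C)\le R\,\dd(B(i+R,0)/B(i,0)C).$$
The sum of these bounds over $i$ telescopes again, and is $O(\ell)$ by \eqref{upper}. The second part of $\Delta_{ij}$ is symmetric. So $\sum_{i,j}\Delta_{ij}=O(\ell)$, and some row $j$ has $\sum_i\Delta_{ij}=O(\ell/q)$.

Add the conclusions of Lemma \ref{oneStep} along this row. Using \eqref{gLip}, we obtain
\begin{align*}
\dd(B(q,j)/B(0,j)C)&\ge\sum_{l\ne2}\sum_{i=0}^{q-R}\big(g(i+a_l)-g(i)\big)-O\big((\delta+1/q)\ell\big)\\
&\ge a\,\big(g(q)-g(0)\big)-O\big((\delta+1/q)\ell\big).
\end{align*}
Compare this with \eqref{upper}, noting that $g(q)-g(0)\approx\ell$. We get $A_1\ge a-O(\delta+1/q+\delta_0)$. The mirror argument, in the same square and hence the same sector, gives $A_2\ge b-O(\delta+1/q+\delta_0)$. Since $\mathcal V$ is finite, the lemma follows.
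\end{proof}

A function that is nondecreasing in each of two variables is differentiable almost everywhere. (Lebesgue's theorem along diagonals shows that it is pointwise Lipschitz almost everywhere, and then Stepanov's theorem applies.) By Lemma \ref{gradient}, the derivative of $F$ in the direction $(\alpha_0,\beta_0)$ is almost everywhere at least $\min_{\mathcal V}(a\alpha_0+b\beta_0)$. Integrate along almost every line parallel and close to the diagonal of $(0,\alpha_0)\times(0,\beta_0)$. Since $F$ is monotone along these lines and $0\le F\le1$, we obtain \eqref{goal}. This proves Theorem \ref{mainThm}.\qed

\begin{proof}[Proof of Corollary \ref{vinogradov}]
Let $\eta>0$ be small and take $h>1+D/\eta$. We may assume that $|A|$ is large. Let $f_j$ be the distribution of $\varphi(t_1)+\dots+\varphi(t_j)$, with the $t_i$ independent and uniform in $A$. The number of solutions is $|A|^{2h}\|f_h\|_2^2$, and $\|f_j\|_2$ decreases with $j$. We are done unless $\|f_{j+1}\|_2\ge|A|^{-\eta}\|f_j\|_2$ for some $j<h$.

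Decompose $f_j$ and $f_{j+1}$ dyadically in the identity $\|f_{j+1}\|_2^2=\langle f_j*f_1,f_{j+1}\rangle$. We find a set of $n$ vectors on which $f_j\approx\lambda$, and a set of $m$ vectors on which $f_{j+1}\approx\lambda'$, such that
$$\|f_{j+1}\|_2^2\lesssim(\log|A|)^2\lambda\lambda'I/|A|.$$
Here $I$ counts the pairs $(v,t)$ with $t\in A$, $v$ in the first set, and $v+\varphi(t)$ in the second. We also have
$$\lambda\sqrt n\lesssim\|f_j\|_2,\qquad\lambda'\sqrt m\lesssim\|f_{j+1}\|_2,\qquad I\le|A|\min(m,n)\le|A|\sqrt{mn}.$$
Each of these must therefore be sharp up to a factor $|A|^{O(\eta)}$. In particular $m=n|A|^{O(\eta)}$ and $I\ge n|A|^{1-O(\eta)}$. The incidence bound for translates gives $n\ge|A|^{D-O(\eta)}$. Since $\lambda n\lesssim1$, we conclude that $\|f_j\|_2^2\le|A|^{O(\eta)}\lambda^2n\le|A|^{-D+O(\eta)}$.

For the moment curve the equation is invariant under dilations of $A$, so we may assume that $A$ lies in the unit disk.
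\end{proof}

\section{Further Remarks}\label{further}
We first prove the sharpness claim in Corollary \ref{groups}. It suffices to treat the real group. If the structure constants are rational, then $e^{X_1}$ and $e^{X_2}$ generate a lattice $G_{\mathbb Z}$. For integers $\rho_1,\rho_2\ge1$, let $\psi$ be the automorphism that multiplies $X_i$ by $\rho_i$. If $U$ is a sufficiently large fixed ball, then $E=G_{\mathbb Z}\cap\psi(U)$ has $\approx\rho_1^a\rho_2^b$ elements.

For $g\in E$ and $0\le j<\rho_i$, the element $ge^{jX_i}$ lies in $G_{\mathbb Z}\cap\psi(U')$, where $U'$ is a larger fixed ball. Hence $E$ meets $n\lesssim\rho_1^{a-1}\rho_2^b$ cosets of the first subgroup and $m\lesssim\rho_1^a\rho_2^{b-1}$ cosets of the second. It follows that
$$|E|\gtrsim m^{\frac b{a+b-1}}n^{\frac a{a+b-1}}.$$
For a general family, \eqref{mainBound} need not be sharp, since the family need not contain a copy of its nilpotent model.

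Theorem \ref{mainThm} has three limitations. It loses a factor $(mn)^\eps$, and so says nothing new when each point lies on boundedly many of the curves. It requires the curves through a point to form a one-parameter family, so it does not by itself settle the cutting and incidence conjectures of \cite{Z}, for which see \cite{SZ}. Finally, outside the homogeneous examples it requires the flags to stay in a compact set of regular flags.

Compactness enters through the local estimates of Section 2. The proof also uses the fact that a ball in $\KK$ is covered by boundedly many balls of half the radius. We expect that neither is essential for algebraic families.

\begin{conj}
Consider an algebraic family of curves defined over $\mathbb Q$, with $\Omega$ geometrically irreducible, whose brackets span at a generic flag. Let $\mathcal V$ be the set of exponents of a generic flag. There are a proper subvariety $W\subset\Omega$ and a constant $c>0$ such that \eqref{mainBound} holds for every finite set $E$ of flags outside $W$, over any field of characteristic $0$, and over any field of characteristic $p$ provided $|E|\le p^c$.
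\end{conj}

For points and lines in the plane, the positive characteristic case is a recent theorem of Lewko \cite{L}.

\begin{thebibliography}{99}
\bibitem{BB} M.~Bays and E.~Breuillard. Projective geometries arising from Elekes--Szab\'o problems. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54:627--681, 2021.
\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math.} 182:351--389, 2015.
\bibitem{BDG} J.~Bourgain, C.~Demeter, and L.~Guth. Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three. \emph{Ann. of Math.} 184:633--682, 2016.
\bibitem{C} M.~Christ. Convolution, curvature, and combinatorics: a case study. \emph{Internat. Math. Res. Notices}, 1033--1048, 1998.
\bibitem{ESZ} J.~Ellenberg, J.~Solymosi, and J.~Zahl. New bounds on curve tangencies and orthogonalities. \emph{Discrete Analysis} 18, 2016.
\bibitem{HS} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175:1001--1059, 2012.
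\bibitem{H} E.~Hrushovski. On pseudo-finite dimensions. \emph{Notre Dame J. Form. Log.} 54:463--495, 2013.
\bibitem{L} M.~Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.
\bibitem{M} A.~Mudgal. Diameter-free estimates for the quadratic Vinogradov mean value theorem. \emph{Proc. Lond. Math. Soc.} 126, 2023.
\bibitem{NSW} A.~Nagel, E.~M.~Stein, and S.~Wainger. Balls and metrics defined by vector fields I: Basic properties. \emph{Acta Math.} 155:103--147, 1985.
\bibitem{SSS} M.~Sharir, A.~Sheffer, and N.~Solomon. Incidences with curves in $\RR^d$. \emph{Electron. J. Combin.} 23, 2016.
\bibitem{SSZ} M.~Sharir, N.~Solomon, and O.~Zlydenko. Incidences between points and curves with almost two degrees of freedom. \emph{J. Combin. Theory Ser. A} 188, 2022.
\bibitem{SZ} M.~Sharir and J.~Zahl. Cutting algebraic curves into pseudo-segments and applications. \emph{J. Combin. Theory Ser. A} 150:1--35, 2017.
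\bibitem{SlT} D.~Sleator and R.~Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.} 26:362--391, 1983.
\bibitem{St} B.~Street. Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius. \emph{Rev. Mat. Iberoam.} 27:645--732, 2011.
\bibitem{ST} E.~Szemer\'edi and W.~T.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3:381--392, 1983.
\bibitem{TW} T.~Tao and J.~Wright. $L^p$ improving bounds for averages along curves. \emph{J. Amer. Math. Soc.} 16:605--638, 2003.
\bibitem{Z} J.~Zahl. Counting higher order tangencies for plane curves. \emph{Combin. Probab. Comput.} 29:310--317, 2020.
\end{thebibliography}
\end{document}
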